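\documentclass[oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CO}{\mathcal{O}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{$R$-trivial algebraic groups are retract rational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an infinite field, and let $G$ be a smooth connected affine $k$-group. We prove that $G$ is retract
rational if and only if the group of $R$-equivalence classes $G(F)/R$ is trivial for all field extensions $F/k$.
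This was known for tori, and for isotropic simply connected groups, where $G(F)/R$ is the value of the non-stable
$K_1$-functor. The proof uses a transfer for rational curves on $G$ along finite separable field extensions,
which exists without any commutativity or isotropy assumption.

For reductive groups we also show that the failure of weak approximation over an arbitrary valued field is
measured exactly by $R$-equivalence, and that $G(A)/R\cong G(A/m)/R$ for every Henselian local ring $(A,m)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be an affine group scheme over a commutative ring $A$. A \emph{path} in $G$ over $A$ is an $A$-morphism
$\gamma:U\to G$ with $\gamma(0)=1$, where $U\subseteq\Aff^1_A$ is an open subscheme containing the sections
$0$ and $1$. The endpoints $\gamma(1)$ of all paths form a normal subgroup $RG(A)$ of $G(A)$, and
$$
G(A)/R=G(A)/RG(A)
$$
is the group of \emph{$R$-equivalence classes}. Over a field this notion is due to Yu.~Manin; over rings it was
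introduced by Ph.~Gille and A.~Stavrova~\cite{GS}. If $G$ is an isotropic, simply connected, absolutely almost
simple group over a field $k$, then $RG(k)$ is generated by the $k$-points of the unipotent radicals of the
parabolic $k$-subgroups~\cite[Th\'eor\`eme 7.2]{Gi09}. In this case $G(k)/R$ is the Whitehead group $K_1^G(k)$.
Thus $G(-)/R$ extends the non-stable $K_1$-functor to groups which need not be isotropic or simply connected.

Over fields, $R$-equivalence is the principal tool for showing that a group variety is not rational.
Our purpose is to determine which rationality property it measures. We use the following standard terminology.

\begin{defn}
An integral variety $X$ over a field $k$ is \emph{retract rational}~\cite{Sa} if the identity map of some dense
open subvariety of $X$ factors through an open subvariety of an affine space $\Aff^n_k$.
An affine $k$-group $G$ is \emph{$R$-trivial} if $G(F)/R=1$ for every field extension $F/k$.
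\end{defn}

It is elementary that retract rational groups are $R$-trivial. For tori the converse follows from the work of
D.~Saltman~\cite{Sa} and of J.-L.~Colliot-Th\'el\`ene and J.-J.~Sansuc~\cite{CTS77,CTS87}. For isotropic simply
connected groups it is a theorem of Ph.~Gille~\cite[Th\'eor\`eme 5.9]{Gi09}; see~\cite{GS} for versions over
semilocal rings. In both cases one knows in advance some $k$-rational varieties whose $F$-points generate $RG(F)$
for all $F$: a quasi-trivial torus in the first case, and the unipotent radicals in the second.
For an anisotropic semisimple group there is no evident candidate. The paths of a given degree are parametrized by
a $k$-variety, but this variety has no reason to be rational. For smooth projective varieties, whether
$R$-triviality implies retract rationality is an open question~\cite[Remarque 3.8]{CT18}.

We prove the converse for all linear algebraic groups.

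\begin{thm}\label{thm:main}
Let $k$ be an infinite field, and let $G$ be a smooth connected affine $k$-group. The following conditions
are equivalent.
\begin{enumerate}
\item The $k$-variety $G$ is retract rational.
\item The group $G$ is $R$-trivial.
\item The generic point of $G$ belongs to $RG(k(G))$.
\end{enumerate}
\end{thm}

In characteristic $0$ a reductive group and its smooth compactifications have the same $R$-equivalence
classes~\cite{Gi04}, so Theorem~\ref{thm:main} answers the above question for these compactifications.
The known computations of $G(F)/R$ for classical groups~\cite{Me96,ChM98,ChM01} become necessary and
sufficient criteria for retract rationality. Likewise, the groups of type $F_4$ that were shown to be
$R$-trivial in~\cite{ACP} are retract rational.

Theorem~\ref{thm:main} follows from a description of $RG(F)$ which is valid whether or not $G$ is $R$-trivial.
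For a separable extension $F/k$, every element of $RG(F)$ is the value at an $F$-point of a rational
map $\Aff^n_k\dashrightarrow G$ which sends $0$ to $1$ and is \emph{defined over $k$}; see
Theorem~\ref{thm:param}. Such maps take over the role of the unipotent radicals.

Since $R$-equivalence is compatible with specialization, the same is now true of retract rationality,
including in mixed characteristic.

\begin{cor}\label{cor:spec}
Let $G$ be a reductive group scheme over a discrete valuation ring with infinite residue field. If the generic
fiber of $G$ is retract rational, then so is the closed fiber.
\end{cor}

Our main tool is a transfer along a finite separable extension $E/k$. Transfers for $G(-)/R$ were constructed by
V.~Chernousov and A.~Merkurjev~\cite{ChM98} for simply connected classical groups, and were extended by
A.~Stavrova~\cite{St} to the sheaves associated with $K_1^G$. These constructions embed $G$ into a rational
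group with commutative quotient. We transfer paths instead of points, and this is possible for every $G$
(Theorem~\ref{thm:transf}). The product of the Galois conjugates of a path depends on the order of the factors,
and so is not defined over $k$. We move the poles of the conjugates apart, and replace the product by the unique
normalized rational map $\Pro^1\dashrightarrow G$ that has the polar parts of all of them.

This is a Birkhoff factorization problem. Problems of this kind underlie the permutability of B\"acklund
transformations~\cite{TU} and the factorization property of the Beilinson--Drinfeld Grassmannian. We solve ours using
the rigidity of the trivial torsor on $\Pro^1$, which is familiar from the work on the Grothendieck--Serre
conjecture, e.g.~\cite{FP}. The closest geometric precedent is J.~Koll\'ar's smoothing of combs with conjugate
teeth~\cite{Ko}. That method applies to all separably rationally connected varieties, but only over large fields,
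whereas we have to work over $k(x_1,\ldots,x_n)$.

The same tools give two further results on reductive groups. The first is a rigidity theorem. A statement of this type
for $K_1^G$ of type $D_l$ over regular rings with a coefficient field is~\cite[Corollary 1.4]{St}. Tori and isotropic
groups are studied in~\cite{GS}, and discrete valuation rings in~\cite{Gi04,Ce}.

\begin{thm}\label{thm:rigidity}
Let $A$ be a Henselian local ring with residue field $\kappa$, and let $G$ be a reductive group scheme over $A$.
Then the natural map $G(A)/R\to G(\kappa)/R$ is an isomorphism.
\end{thm}

The second computes the defect of weak approximation. Such a formula was known, in particular, for tori~\cite{CTS77},
for the groups $\SL_n(D)$~\cite{Pl}, and over two-dimensional geometric fields~\cite{CTGP}. See also the
introduction of~\cite{BR} for a recent comparison, due to Biswas, of weak approximation and $R$-triviality as
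obstructions to rationality.

\begin{thm}\label{thm:wa}
Let $k$ be a field, and let $k_1,\ldots,k_r$, $r\ge 1$, be its completions with respect to pairwise inequivalent
non-trivial absolute values. Let $G$ be a reductive $k$-group. Then the closures of $RG(k)$ and $G(k)$ in
$\prod_i G(k_i)$ are
$$
\overline{RG(k)}=\prod_{i=1}^r RG(k_i),\qquad \overline{G(k)}=G(k)\cdot\prod_{i=1}^r RG(k_i).
$$
In particular, $G(k)$ is dense in $\prod_i G(k_i)$ if and only if the map $G(k)/R\to\prod_i G(k_i)/R$ is surjective.
\end{thm}

The group structure is essential for our method, and we do not settle the question of~\cite{CT18} for arbitrary
varieties. Also, a transfer of paths sees only the subgroup $RG$. It does not provide transfers for $G(-)/R$ itself,
and it leaves open whether $G(k)/R$ is abelian for every reductive group~\cite[\S 7]{CT22}.

Reductive groups are assumed to have connected fibers throughout.

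\section{Transfers for paths}

Let $G$ be an affine group scheme over a ring $A$, let $V\subseteq\Aff^n_A$ be an open subscheme, and let
$\phi:V\to G$ be an $A$-morphism. For $a,b\in V(A)$ the map $t\mapsto\phi(a)^{-1}\phi(a+t(b-a))$ is a path,
and therefore
\begin{equation}\label{eq:line}
\phi(a)^{-1}\phi(b)\in RG(A).
\end{equation}

\begin{defn}
A \emph{rational family} in $G$ over $A$ is an $A$-morphism $\phi:V\to G$ with $\phi(0)=1$, where $V$ is an open
subscheme of some $\Aff^n_A$ containing the zero section.
\end{defn}

By~\eqref{eq:line}, a rational family satisfies $\phi(V(B))\subseteq RG(B)$ for every $A$-algebra $B$.

Let $E/k$ be a finite separable field extension. We denote by $\Aff(E)$ the Weil restriction of $\Aff^1_E$ to $k$.
It is an affine space over $k$, and $\Aff(E)(B)=E\otimes_k B$ for any $k$-algebra $B$. Let
$$
e\in E\otimes_k E=\Aff(E)(E)
$$
be the primitive idempotent that is sent to $1$ by the multiplication map. The following theorem is the basis
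of the paper.

\begin{thm}\label{thm:transf}
Let $E/k$ be a finite separable field extension, let $G$ be a smooth affine $k$-group, and let $\gamma:U\to G_E$
be a path over $E$. Then there is a rational family
$$
N\gamma:V\to G,\qquad V\subseteq\Aff(E),
$$
over $k$ with the following properties.
\begin{enumerate}
\item The rational maps $t\mapsto N\gamma(te)$ and $\gamma$ from $\Aff^1_E$ to $G_E$ coincide.
\item If $k$ is infinite, then $e\in V(E)$, and hence $N\gamma(e)=\gamma(1)$.
\item Every $u\in V(k)\subseteq E$ belongs to $U(E)$, and for any homomorphism $\mu:G\to T$ to a commutative
affine $k$-group one has
$$
\mu\bigl(N\gamma(u)\bigr)=N_{E/k}\bigl(\mu(\gamma(u))\bigr).
$$
\end{enumerate}
\end{thm}

The family $N\gamma$ depends on an auxiliary choice, which we suppress in the notation. The proof relies on the
following standard fact. We include the argument, since we need it for all smooth affine groups.

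\begin{lem}\label{lem:open}
Let $S$ be a Noetherian scheme, let $G$ be a smooth affine group scheme over $S$, and let $\CE$ be a $G$-torsor
over $\Pro^1_S$. Fix $o\in\Pro^1(S)$ and a section $c$ of $o^*\CE$. Consider the functor that sends an
$S$-scheme $Y$ to the set of sections of $\CE$ over $\Pro^1_Y$ whose value at $o$ is $c$.
This functor is represented by an open subscheme of $S$.
\end{lem}
\begin{proof}
The scheme $\CE$ is affine and of finite type over $\Pro^1_S$. By~\cite[no.~221, \S 4.c]{FGA} its functor of
sections is represented by a scheme locally of finite type over $S$. Prescribing the value at $o$ defines a closed
subscheme $S'$ of that scheme.

Since $G$ is affine over $S$, we have $G(\Pro^1_Y)=G(Y)$. Hence two sections over $\Pro^1_Y$ that agree at $o$ are
equal, that is, $S'\to S$ is a monomorphism.

Let $Y$ be an affine $S$-scheme, let $Y_0\subseteq Y$ be given by an ideal $J$ with $J^2=0$, and take
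$x_0\in S'(Y_0)$. As $\CE$ is smooth over $\Pro^1_S$, the section $x_0$ lifts locally on $\Pro^1_Y$. Since $x_0$
trivializes $\CE$ over $\Pro^1_{Y_0}$, the local lifts form a torsor under the pullback to $\Pro^1_{Y_0}$ of the
quasi-coherent module $\Lie(G_{Y_0})\otimes J$. The first cohomology group of this pullback is zero, so $x_0$ lifts
to a section $x$ over $\Pro^1_Y$. We have $x(o)g=c$ for a unique $g\in G(Y)$, and $g$ is trivial on $Y_0$. Then
$xg\in S'(Y)$ lifts $x_0$. Thus $S'\to S$ is a smooth monomorphism, and so an open
immersion~\cite[Th\'eor\`eme 17.9.1]{EGA}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transf}]
Let $L/k$ be a finite Galois extension containing $E$. The letters $\sigma,\tau$ will run over the $k$-embeddings
$E\to L$, and a superscript $\sigma$ will denote base change along $\sigma$. The affine space $X=\Aff(E)_L$ has
coordinates $u_\sigma$ such that $u_\sigma(a)=\sigma(a)$ for $a\in E=\Aff(E)(k)$. The point $e^\sigma\in X(L)$
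is the basis vector with $u_\sigma=1$ and $u_\tau=0$ for $\tau\neq\sigma$.

Write $U=\{h\neq 0\}$, where $h\in E[t]$ and $h(0)=1$. Fix $m>\deg h$, and set $H(a,b)=b^mh(a/b)$. This is a
homogeneous polynomial divisible by $b$, and $H(0,b)=b^m$. Choose $p\in E$ such that the elements
$p_\sigma=\sigma(p)$ are non-zero and pairwise distinct. If $k$ is infinite, we require in addition that
\begin{equation}\label{eq:p}
H^\sigma(p_\sigma,\,p_\sigma-p_\tau)\neq 0\quad\mbox{for all}\quad\sigma\neq\tau.
\end{equation}
This is possible, because these conditions define a non-empty open subset of $X$, and $\Aff(E)(k)$ is Zariski
dense in $X$ when $k$ is infinite.

Let $s$ be the coordinate on $\Pro^1$. Define $Z_\sigma\subseteq\Aff^1_X$ by the equation
$$
H^\sigma(u_\sigma p_\sigma,\,p_\sigma-s)=0.
$$
Up to sign, the left hand side is monic in $s$. Hence $Z_\sigma$ is finite over $X$, it is closed in $\Pro^1_X$, and
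it remains an effective Cartier divisor after any base change. It contains the section $s=p_\sigma$. On the
complement of $Z_\sigma$ in $\Pro^1_X$ the function $u_\sigma p_\sigma/(p_\sigma-s)$ is regular, takes values in
$U^\sigma$, and vanishes at $s=\infty$. We obtain elements
$$
g_\sigma=\gamma^\sigma\Bigl(\frac{u_\sigma p_\sigma}{p_\sigma-s}\Bigr)\in G(\Pro^1_X\setminus Z_\sigma),
\qquad g_\sigma|_{s=\infty}=1.
$$

Let $S\subseteq X$ be the set of points over which the $Z_\sigma$ are pairwise disjoint and do not meet the section
$s=0$. It is open, since the $Z_\sigma$ are finite over $X$. It contains the origin, where the fiber of $Z_\sigma$ is
supported at $s=p_\sigma$. On $S$ each $u_\sigma$ takes values in $U^\sigma$, and
\begin{equation}\label{eq:g0}
g_\sigma|_{s=0}=\gamma^\sigma(u_\sigma).
\end{equation}
The open subschemes $W_\sigma=\Pro^1_S\setminus\bigcup_{\tau\neq\sigma}Z_\tau$ cover $\Pro^1_S$, and any two
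distinct ones intersect in $W=\Pro^1_S\setminus\bigcup_\tau Z_\tau$. Let $\CE$ be the right $G$-torsor over
$\Pro^1_S$ obtained from the trivial torsors over the $W_\sigma$ by identifying, over $W$, a section $x$ of the
$\sigma$-th torsor with the section $g_\tau^{-1}g_\sigma x$ of the $\tau$-th one. All $g_\sigma$ are equal to $1$
at infinity, so the unit sections define a section $c$ of $\CE$ along $s=\infty$.

For an $S$-scheme $Y$, a section of $\CE$ over $\Pro^1_Y$ is a family of elements $x_\sigma\in G(W_{\sigma,Y})$ such
that the product $\beta=g_\sigma x_\sigma\in G(W_Y)$ does not depend on $\sigma$. The element $\beta$ determines the
section, since $W_Y$ is schematically dense in $\Pro^1_Y$. So the sections with value $c$ at infinity correspond to the
elements $\beta\in G(W_Y)$ such that
\begin{equation}\label{eq:RH}
\beta|_{s=\infty}=1,\qquad g_\sigma^{-1}\beta\ \mbox{extends to}\ W_{\sigma,Y}\ \mbox{for every}\ \sigma.
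\end{equation}
By Lemma~\ref{lem:open} there is an open subscheme $S'\subseteq S$ such that~\eqref{eq:RH} has a solution
if and only if $Y\to S$ factors through $S'$, and the solution is then unique. From now on $\beta$ denotes the
solution for $Y=S'$.

An element $\rho$ of the Galois group of $L/k$ acts semilinearly on $\Pro^1_X$ and on $G_L$. It preserves the
sections $s=0$ and $s=\infty$, and it carries the pair $(Z_\sigma,g_\sigma)$ to $(Z_{\rho\sigma},g_{\rho\sigma})$.
Thus it permutes the conditions~\eqref{eq:RH}. Consequently $S'$ is Galois stable, and by uniqueness $\beta$ is
Galois equivariant. It follows that $S'=V_L$ for an open subscheme $V\subseteq\Aff(E)$, and that
$\beta|_{s=0}:S'\to G_L$ descends to a $k$-morphism
$$
N\gamma:V\to G.
$$

Fix $\sigma$, and let $Y$ be the intersection of $S$ with the line spanned by $e^\sigma$. Over $Y$ we have
$g_\tau=1$ for all $\tau\neq\sigma$. Since $W_\tau$ does not meet $Z_\sigma$ for such $\tau$, the element $g_\sigma$
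is a solution of~\eqref{eq:RH} over $Y$. Hence $Y\subseteq S'$, and by~\eqref{eq:g0} we have
$N\gamma(te^\sigma)=\gamma^\sigma(t)$ on $Y$. As $Y$ contains the origin, this shows that $N\gamma$ is a rational
family, and proves (1).

To prove (2), it is now enough to check that $e^\sigma\in S$. Over this point the fiber of $Z_\tau$, $\tau\neq\sigma$,
is supported at $s=p_\tau$, and the fiber of $Z_\sigma$ is given by $H^\sigma(p_\sigma,p_\sigma-s)=0$. The latter
does not contain $p_\tau$ by~\eqref{eq:p}. It does not contain $0$, because
$H^\sigma(p_\sigma,p_\sigma)=p_\sigma^mh^\sigma(1)\neq0$.

We have already seen that $u_\sigma$ takes values in $U^\sigma$ on $S$, which gives the first claim of (3).
Since $T$ is commutative, for every $\sigma$ we have
$$
\mu(\beta)\prod_\tau\mu(g_\tau)^{-1}=\mu(g_\sigma^{-1}\beta)\prod_{\tau\neq\sigma}\mu(g_\tau)^{-1},
$$
and the right hand side extends to $W_{\sigma,S'}$. So the left hand side belongs to $T(\Pro^1_{S'})=T(S')$. It is
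equal to $1$, as this is its value at infinity. Setting $s=0$ and using~\eqref{eq:g0}, we obtain (3).
\end{proof}

Property (3) gives the norm principle for $R$-trivial elements. For reductive groups over perfect fields it is due
to Ph.~Gille and A.~Merkurjev~\cite{Gi97,Me-norm}.

\begin{cor}\label{cor:norm}
Let $k$ be an infinite field, and let $\mu:G\to T$ be a homomorphism from a smooth affine $k$-group to a
commutative affine $k$-group. For any finite separable extension $E/k$ one has
$$
N_{E/k}\bigl(\mu(RG(E))\bigr)\subseteq\mu\bigl(RG(k)\bigr).
$$
\end{cor}
\begin{proof}
Let $\gamma$ be a path over $E$. Then $\gamma'(t)=\gamma(1-t)^{-1}\gamma(1)$ is a path as well. Since $k$ is
infinite, there is $u\in E$ such that $N\gamma$ is defined at $u$ and $N\gamma'$ is defined at $1-u$. We have
$\gamma(u)\gamma'(1-u)=\gamma(1)$. By Theorem~\ref{thm:transf}~(3), the element
$N\gamma(u)\cdot N\gamma'(1-u)\in RG(k)$ is mapped by $\mu$ to $N_{E/k}(\mu(\gamma(1)))$.
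\end{proof}

\begin{rem}
If $G$ is rational, then $RG(E)=G(E)$. Thus the norm principle which is assumed in~\cite[Theorem 3.4]{St} holds
automatically, in every characteristic.
\end{rem}

The next consequence is a form of the unirationality of reductive groups. It will be used in the last two sections.

\begin{cor}\label{cor:smooth}
Let $G$ be a reductive group over a field $k$. Then there is a rational family $\phi:V\to G$ over $k$ which
is smooth at $0$.
\end{cor}
\begin{proof}
Let $E/k$ be a finite separable extension that splits $G$. There are paths $\gamma_1,\ldots,\gamma_n$ over $E$ whose
tangent vectors at $0$ span $\Lie(G_E)$. Indeed, we can take the root subgroups, together with the paths
$t\mapsto\lambda(1+t-t^2)$, where $\lambda$ runs over a basis of the cocharacter lattice of a split maximal torus. Set
$$
\phi(u_1,\ldots,u_n)=N\gamma_1(u_1)\cdots N\gamma_n(u_n).
$$
By Theorem~\ref{thm:transf}~(1) the differential of $\phi$ at $0$ becomes surjective over $E$. Hence it is surjective.
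\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:spec}}

The essential implication of Theorem~\ref{thm:main} is the case $F=k(G)$ of the following statement.

\begin{thm}\label{thm:param}
Let $k$ be an infinite field, let $G$ be a smooth affine $k$-group, and let $F/k$ be a separable, not necessarily
algebraic, field extension. Then
$$
RG(F)=\bigcup_\phi\phi(V(F)),
$$
where $\phi:V\to G$ runs over all rational families defined over $k$.
\end{thm}
\begin{proof}
The right hand side is contained in $RG(F)$ by~\eqref{eq:line}. Conversely, let $\gamma$ be a path over $F$.
It is defined over a subfield $E\subseteq F$ finitely generated over $k$. Since $E/k$ is separable, $E$ is a finite
separable extension of a purely transcendental subfield $K=k(x_1,\ldots,x_n)$. Set $d=[E:K]$.

We apply Theorem~\ref{thm:transf} to the extension $E/K$ and the group $G_K$. After choosing a $K$-basis of $E$, we
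get an open subscheme $V_0\subseteq\Aff^d_K$ containing $0$, a $k$-morphism $N\gamma:V_0\to G$, and a point
$e\in V_0(E)$, such that
$$
N\gamma(0)=1,\qquad N\gamma(e)=\gamma(1).
$$

The scheme $\Aff^d_K$ is the generic fiber of the projection $\Aff^n_k\times_k\Aff^d_k\to\Aff^n_k$. Therefore
there are a dense open subvariety $B\subseteq\Aff^n_k$, an open subvariety $V\subseteq B\times_k\Aff^d_k$ with generic
fiber $V_0$, and a $k$-morphism $\phi:V\to G$ extending $N\gamma$. Shrinking $B$, we may assume that $V$ contains
$B\times\{0\}$ and that $\phi$ is equal to $1$ there. As $k$ is infinite, $B$ has a $k$-point $b$. If we take $(b,0)$
as the origin of $\Aff^{n+d}_k$, then $\phi$ is a rational family over $k$. The image of $e$ in $V(E)\subseteq V(F)$
is sent by $\phi$ to $\gamma(1)$.
\end{proof}

It follows that $R$-trivial elements can be lifted from residue fields, just as products of elementary matrices can.

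\begin{cor}\label{cor:lift}
Let $k$ and $G$ be as in Theorem~\ref{thm:param}. Let $A$ be a semilocal $k$-algebra whose residue fields
$\kappa_1,\ldots,\kappa_r$ at the maximal ideals are separable over $k$. Then the map $RG(A)\to\prod_iRG(\kappa_i)$
is surjective.
\end{cor}
\begin{proof}
It is enough to lift $(g,1,\ldots,1)$ for $g\in RG(\kappa_1)$. Write $g=\phi(w)$, where $\phi:V\to G$,
$V\subseteq\Aff^n_k$, is a rational family over $k$ and $w\in V(\kappa_1)$. Choose $a\in A^n$ with residues
$w,0,\ldots,0$. Then $a\in V(A)$, and $\phi(a)$ is the required lift.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (1). Let $U\subseteq G$ be a dense open subvariety, let $V\subseteq\Aff^n_k$ be open, and let
$i:U\to V$ and $r:V\to U$ satisfy $r\circ i=\mathrm{id}_U$. For a field extension $F/k$ the set
$U(F)=r(V(F))$ is Zariski dense in $G_F$, because $F$ is infinite and $G_F$ is irreducible. So for any
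$g\in G(F)$ there is $a\in U(F)$ with $ag\in U(F)$. Then $g=r(i(a))^{-1}r(i(ag))$ lies in $RG(F)$
by~\eqref{eq:line}. This proves (2).

Condition (3) is a special case of (2).

Assume (3). Since $G$ is smooth, $k(G)/k$ is separable. By Theorem~\ref{thm:param} the generic point of $G$ is equal
to $\phi(w)$ for a rational family $\phi:V\to G$ over $k$ and a point $w\in V(k(G))$. This point extends to a morphism
$i:U\to V$ on a dense open subvariety $U\subseteq G$, and $\phi\circ i$ is the inclusion of $U$ into $G$. Hence
the identity of $U$ factors through $\phi^{-1}(U)$, which is open in an affine space. This proves (1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spec}]
Let $K$ and $\kappa$ be the fraction field and the residue field of the base ring. The local ring of the scheme $G$
at the generic point of its closed fiber is a discrete valuation ring with residue field $\kappa'=\kappa(G_\kappa)$.
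Let $K'$ be the fraction field of its completion. Since $G_K$ is retract rational, $G(K')/R=1$ by
Theorem~\ref{thm:main}. For a reductive group over a Henselian discrete valuation ring, the groups of $R$-equivalence
classes over the fraction field and over the residue field are isomorphic; see~\cite[Theorem 2.4]{Ce}, which
extends~\cite{Gi04}. Hence $G(\kappa')/R=1$, and $G_\kappa$ satisfies condition (3) of Theorem~\ref{thm:main}.
\end{proof}

\section{Rigidity}

In this section $A$ is a Henselian local ring with maximal ideal $m$ and residue field $\kappa$, and $G$ is a
reductive group scheme over $A$. The main step towards Theorem~\ref{thm:rigidity} is the following lemma.

\begin{lem}\label{lem:pathlift}
Every path in $G$ over $\kappa$ is the reduction of a path over $A$.
\end{lem}

We will use the Cartan decomposition in the following form~\cite{AHH}. Let $\CO$ be a complete discrete valuation ring
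with uniformizer $\pi$, and let $G'$ be a reductive group scheme over $\CO$. Then every element of $G'(\CO[1/\pi])$
can be written as $a\lambda(\pi)b$, where $a,b\in G'(\CO)$ and $\lambda:\Gm\to G'$ is a cocharacter over $\CO$.

\begin{proof}[Proof of Lemma~\ref{lem:pathlift}]
The ring $A$ is a filtered direct limit of Noetherian Henselian local rings along local homomorphisms. The group
and the path are defined at a finite stage, so we may assume that $A$ is Noetherian.

Let $\gamma:U\to G_\kappa$ be a path, and let $x_1,\ldots,x_r$ be the points of $\Pro^1_\kappa\setminus U$. If
$x_i\neq\infty$, let $P_i\in A[t]$ be a monic lift of the minimal polynomial of $x_i$, and set
$$
D_i=\Spec A[t]/(P_i),\qquad B_i=\varprojlim_n A[t]/(P_i^n).
$$
If $x_i=\infty$, we use the same formulas with $A[t^{-1}]$ in place of $A[t]$ and with $P_i=t^{-1}$. The closed
subschemes $D_i\subseteq\Pro^1_A$ are finite over $A$. They are disjoint from each other and from the sections $0$
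and $1$, because this is so in the closed fiber. Put $\tilde U=\Pro^1_A\setminus\bigcup_iD_i$.

The ring $B_i/(P_i)$ is local and finite over $A$, and $B_i$ is $P_i$-adically complete. Hence $B_i$ is a Henselian
local ring. Its quotient $\CO_i=B_i/mB_i$ is the completed local ring of $\Pro^1_\kappa$ at $x_i$, and $P_i$ is a
uniformizer of $\CO_i$. Write
$$
\gamma=a_i\lambda_i(P_i)b_i\quad\mbox{in}\quad G(\CO_i[1/P_i])
$$
according to the Cartan decomposition. Both $G$ and the scheme of cocharacters of $G$ are smooth over
$A$~\cite[Exp.~XI, Corollaire 4.2]{SGA3}. By Hensel's lemma, $a_i$ and $\lambda_i$ lift to an element $\tilde a_i$ and
a cocharacter $\tilde\lambda_i$ over $B_i$. Set $g_i=\tilde a_i\tilde\lambda_i(P_i)\in G(B_i[1/P_i])$.

Glue the trivial $G$-torsors over $\tilde U$ and over the schemes $\Spec B_i$ by means of the elements
$g_i$~\cite{BL}. This gives a $G$-torsor $\CE$ over $\Pro^1_A$ whose global sections are the elements
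$\beta\in G(\tilde U)$ with $g_i^{-1}\beta\in G(B_i)$ for all $i$. The sections of its restriction to $\Pro^1_\kappa$
have the same description, with $U$ and $\CO_i$ in place of $\tilde U$ and $B_i$. Since $g_i^{-1}\gamma=b_i$, the
path $\gamma$ is such a section, and its value at $t=0$ is $1$.

Apply Lemma~\ref{lem:open} with $S=\Spec A$, $o=0$ and $c=1$. The resulting open subscheme contains the closed point
of $\Spec A$, so it is all of $\Spec A$. Hence $\CE$ has a section $\tilde\gamma\in G(\tilde U)$ with
$\tilde\gamma(0)=1$. By uniqueness its reduction is $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
The map $G(A)\to G(\kappa)$ is surjective by Hensel's lemma, and $RG(A)\to RG(\kappa)$ is surjective by
Lemma~\ref{lem:pathlift}. So it suffices to show that every $g\in G(A)$ with trivial reduction lies in $RG(A)$.

By Corollary~\ref{cor:smooth} there is a rational family $\phi$ over $\kappa$, defined on an open subscheme of some
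$\Aff^n_\kappa$, which is smooth at $0$. Let $w_1,\ldots,w_n$ be a basis of $\kappa^n$. The maps
$\gamma_j(t)=\phi((t-t^2)w_j)$ are paths over $\kappa$, and their tangent vectors at $0$ span $\Lie(G_\kappa)$.
Lift them to paths $\tilde\gamma_j$ over $A$, and consider the rational family
$$
\psi(t_1,\ldots,t_n)=\tilde\gamma_1(t_1)\cdots\tilde\gamma_n(t_n).
$$
It is a morphism of smooth $A$-schemes with surjective differential at the origin of the closed fiber, so it is smooth
at that point. Hence the $A$-scheme $\psi^{-1}(g)$ has a $\kappa$-point at which it is smooth. This point lifts to
an $A$-point $a$, and $g=\psi(a)\in RG(A)$ by~\eqref{eq:line}.
\end{proof}

\section{Weak approximation}

A completion of $k$ need not be separable over $k$, so Theorem~\ref{thm:param} does not always apply to it directly.
The following approximate version is sufficient.

\begin{lem}\label{lem:approx}
Let $k_v$ be the completion of a field $k$ with respect to a non-trivial absolute value, and let $G$ be a reductive
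$k$-group. For any $g\in RG(k_v)$ there is a rational family $\phi:V\to G$ over $k$ such that $g$ lies in the closure
of $\phi(V(k_v))$.
\end{lem}
\begin{proof}
We have $g\in RG(E)$ for a subfield $E\subseteq k_v$ finitely generated over $k$. Represent $E$ as the residue field
of a point of an affine space over $k$, and let $A$ be the henselization of the local ring of this point. Then $A$ is a
domain, and it is a filtered union of smooth $k$-algebras. In particular, its fraction field $F$ is separable over $k$.

By Lemma~\ref{lem:pathlift} the element $g$ lifts to $\tilde g\in RG(A)\subseteq RG(F)$. The field $k$ is infinite, so
Theorem~\ref{thm:param} gives a rational family $\phi:V\to G$ over $k$ and a point $w\in V(F)$ with $\tilde g=\phi(w)$.
Choose a smooth subalgebra $k[X]\subseteq A$ so large that $\tilde g\in G(k[X])$ and $w\in V(k(X))$. Thus $\tilde g$
is a morphism $X\to G$, and on a dense open subvariety $X^0\subseteq X$ it factors as $\phi\circ w$.

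The composition $k[X]\to A\to E\to k_v$ is a point $x\in X(k_v)$ with $\tilde g(x)=g$. Since $X$ is smooth, the implicit
function theorem shows that $X^0(k_v)$ is dense in $X(k_v)$. Hence $g$ lies in the closure of
$\tilde g(X^0(k_v))\subseteq\phi(V(k_v))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wa}]
Set $\Pi=\prod_iRG(k_i)$. By Corollary~\ref{cor:smooth}, the implicit function theorem and~\eqref{eq:line}, each
$RG(k_i)$ contains a neighbourhood of $1$ in $G(k_i)$. So $\Pi$ is an open normal subgroup of $\prod_iG(k_i)$, and
the subgroups $\Pi$ and $G(k)\Pi$ are closed. Both formulas will therefore follow once we know that
$\Pi\subseteq\overline{RG(k)}$.

As $\overline{RG(k)}$ is a closed subgroup, by Lemma~\ref{lem:approx} and by symmetry it is enough to treat elements
$(\phi(w),1,\ldots,1)$, where $\phi:V\to G$, $V\subseteq\Aff^n_k$, is a rational family over $k$ and $w\in V(k_1)$.
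By the approximation theorem for absolute values, there is a sequence $a_j\in k^n$ that converges to $w$ in $k_1^n$
and to $0$ in $k_i^n$ for $i>1$. For large $j$ we have $a_j\in V(k)$. The elements $\phi(a_j)$ belong to $RG(k)$
and converge to $(\phi(w),1,\ldots,1)$.
\end{proof}

\end{document}
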